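\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sE}{\mathcal{E}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Rigidity of Coxeter groups with Menger boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haulmark, Hruska, and Sathaye proved that a Coxeter group whose nerve is a complete graph on $n\ge5$ vertices has the Menger curve as its visual boundary. In this article we show that these Menger curves are rigid. Together with its triangle circles, the boundary determines the Coxeter system and has only the obvious symmetries. If all labels equal one integer $m$ exceeding an absolute constant, the same holds for the quasisymmetric structure of the boundary, for every $n\ge5$. For such $m$, and also for $m=3$, we obtain the exact quasi-isometry classification.
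\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Introduction}

Coxeter groups whose nerve is the complete graph $K_n$ are a basic source of groups with Menger boundary. Write $W_{n,m}$ for the group with $n$ generators and all labels $m_{st}$ equal to $m\ge3$. Benakli \cite{Benakli} showed that the boundary of $W_{n,m}$ is the Menger curve when $n\ge5$ and $m\ge4$, the word hyperbolic case. Haulmark--Hruska--Sathaye \cite[Theorem~1.2]{HHS} proved that for arbitrary labels the visual boundary is a circle if $n=3$, a Sierpi\'nski carpet if $n=4$, and a Menger curve if $n\ge5$. Dani--Haulmark--Walsh \cite{DHW} found many right-angled examples, and Danielski--Kapovich--\'Swi\k{a}tkowski \cite{DKS} characterized the hyperbolic Coxeter groups with Menger boundary.

For $n\ge5$ the theorem of \cite{HHS} assigns the same space to every group in the family. One would like to identify each boundary precisely enough to tell it from the others. The following question appears for $m=3$ as Question~1.6 of \cite{HHS}.

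\begin{quest}
\label{quest:QI}
Which of the groups $W_{n,m}$ with $n\ge5$ are quasi-isometric?
\end{quest}

Field--Gupta--Lyman--Stark \cite{FGLS} used bounds on conformal dimension to show that each $m$ gives infinitely many quasi-isometry classes. In this article we sharpen the Menger curve theorem to a complete classification of the boundaries, equipped with either of two natural structures. A \emph{triangle circle} is the limit set of a coset of a three-generator special subgroup.

\begin{thm}
\label{thm:Main}
There is an absolute constant $m_0$ such that the following holds. Let $W$ and $W'$ be Coxeter groups with nerves $K_n$ and $K_{n'}$, where $n,n'\ge5$, and with Davis--Moussong complexes $\Sigma$ and $\Sigma'$. Thus $\partial W$ and $\partial W'$ are Menger curves.
\begin{enumerate}
\item\label{item:Circles} For arbitrary labels, each homeomorphism $\partial W'\to\partial W$ that carries the family of triangle circles onto the family of triangle circles is induced by a unique cellular isomorphism $\Sigma'\to\Sigma$.
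\item\label{item:QS} If $W=W_{n,m}$ and $W'=W_{n',m'}$ with $m\ge m_0$ and $m'\ge4$, then each quasisymmetric homeomorphism $\partial W'\to\partial W$ is induced by a unique cellular isomorphism.
\item\label{item:QI} If $W=W_{n,m}$ and $W'=W_{n',m'}$ with $m=3$ or $m\ge m_0$, then each quasi-isometry $\Sigma'\to\Sigma$ is at bounded distance from a unique cellular isomorphism.
\end{enumerate}
\end{thm}

A cellular isomorphism exists only if the labeled nerves are isomorphic (Remark~\ref{rem:Aut}). Hence Question~\ref{quest:QI} has the following answer for all but finitely many $m$.

\begin{cor}
\label{cor:Main}
Let $n,n'\ge5$, and suppose $m=3$ or $m\ge m_0$. Then $W_{n',m'}$ is quasi-isometric to $W_{n,m}$ if and only if $(n',m')=(n,m)$. The quasi-isometry group of $W_{n,m}$ is $W_{n,m}\rtimes\Sym(n)$. Each finitely generated group quasi-isometric to $W_{n,m}$ maps with finite kernel onto a finite index subgroup of this group.
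\end{cor}

The closest earlier results that we know are the rigidity theorems of Bourdon--Pajot and Xie for Fuchsian buildings \cite{BP,Xie}, and of Bonk--Kleiner--Merenkov for Schottky sets \cite{BKM}, which applies to the hyperbolic groups with $n=4$. These rely on a Loewner metric and on an ambient round sphere, respectively. We use neither. Note that $m_0$ does not depend on $n$, although the conformal dimension of $\partial W_{n,m}$ tends to infinity with $n$ \cite{FGLS}.

Part~(\ref{item:Circles}) rests on the observation that the polygons of $\Sigma$ are exactly the nonzero cohomology classes that are nontrivial on the fewest triangle circles. Most of the work goes into part~(\ref{item:QS}). We show that the energy of a suitable function on $\partial W$, at the critical exponent, is bounded by a count of cohomology classes supported on its level sets. Since that count is a topological invariant, the quasisymmetries generate a locally compact group. An area comparison then identifies this group.

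Several techniques are borrowed. Estimating resistances by reflection goes back to Barlow--Bass \cite{BB}, and critical exponents on Coxeter boundaries were studied by Bourdon--Kleiner \cite{BK}. We use De Giorgi's iteration, and Cheeger's principle that a function of finite energy is almost harmonic at small scales \cite{Cheeger}. The count of classes is a form of persistent cohomology (compare \cite{CEHM}). The area comparison is Gromov--Thurston straightening applied to a coupling, in the spirit of Bader--Furman--Sauer \cite{BFS}.

\subsection{Related Problems and Open Questions}

We have not computed $m_0$, and the proof gives a large value. Our estimates also use the symmetry among the generators. Thus we do not settle the following question, which concerns both unequal labels and the range $4\le m<m_0$.

\begin{quest}
Does Theorem~\ref{thm:Main}(\ref{item:QI}) hold for all Coxeter groups with at least five generators and $3\le m_{st}<\infty$?
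\end{quest}

\begin{quest}
For which $n\ge5$ and $m\ge4$ is $\partial W_{n,m}$ quasisymmetric to a Loewner space?
\end{quest}

\section{Level sets in the Menger curve}
\label{sec:LevelSets}

This section collects the topological facts that we need about the Menger curve $Z$. All cohomology in this article has coefficients in $\F_2$. We write $\osc(u,A)=\sup_Au-\inf_Au$.

\begin{prop}
\label{prop:Faithful}
A homeomorphism of $Z$ that acts trivially on $\check H^1(Z)$ is the identity.
\end{prop}

\begin{proof}
Any other homeomorphism $h$ moves some small embedded circle $\gamma$ off itself. Since $\dim Z=1$, restriction maps $\check H^1(Z)$ onto $\check H^1(\gamma\sqcup h\gamma)$. So some class is nontrivial on $\gamma$ and trivial on $h\gamma$.
\end{proof}

\begin{defn}
For a continuous $u\colon Z\to\mathbb{R}$ and an interval $I=[a,a']$, let $V_u(I)$ be the space of classes in $\check H^1(Z)$ that vanish on both $\{u\le a'\}$ and $\{u\ge a\}$. Set
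\[
 N_u(\epsilon)=\sum_{i\in\mathbb{Z}}\dim V_u\bigl([i\epsilon,(i+1)\epsilon]\bigr).
\]
Observe that $N_{u\circ f}=N_u$ for every homeomorphism $f$ of $Z$.
\end{defn}

\begin{prop}
\label{prop:Count}
Let $t$ be the midpoint of $I$. If $u^{-1}(t)$ is covered by $k\ge1$ connected subsets of $u^{-1}(I)$, then $\dim V_u(I)\le k-1$. In particular, if $Z$ is covered by $M$ connected sets on which $u$ has oscillation less than $\epsilon/2$, then $N_u(\epsilon)\le M$.
\end{prop}

\begin{proof}
By the Mayer--Vietoris sequence, each $\alpha\in V_u(I)$ is the coboundary of a locally constant function $\varphi$ on $u^{-1}(I)$. By naturality, $\alpha$ depends only on the restriction of $\varphi$ to $u^{-1}(t)$, modulo constants. This proves the first claim. For the second, each of the $M$ sets meets at most one midpoint level, and $V_u(I)=0$ if $u^{-1}(t)$ is empty.
\end{proof}

The next estimate, modeled on Young's inequality \cite{Young}, is needed only for small $n$.

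\begin{prop}
\label{prop:Rectangle}
Let $q<2$, and let $(u,v)\colon Z\to[0,L]\times[0,1]$ be a continuous map whose image has area zero. Suppose four continua are mapped into the four sides of the rectangle, and cyclically consecutive continua intersect. Suppose also that $V_u(I)=0$ whenever $|I|\ge2$, and that $N_u(\epsilon)\le ML\epsilon^{-q}$ and $N_v(\epsilon)\le M\epsilon^{-q}$ for $\epsilon\le1$. Then $L$ is bounded in terms of $M$ and $q$.
\end{prop}

\begin{proof}
For $\alpha\ne0$, let $I_u(\alpha)$ be the set of $t$ such that $\alpha$ vanishes on $\{u\le t\}$ and on $\{u\ge t\}$. It is a possibly empty open interval of length at most $2$. Likewise $|I_v(\alpha)|\le1$. Let $y$ be an interior point of the rectangle outside the image. The generator of $H^1(\mathbb{R}^2-y)$ pulls back to a class $\alpha$ that is nonzero on a loop following the four continua, and $y$ lies in the box $I_u(\alpha)\times I_v(\alpha)$. So these boxes cover a set of area $L$.

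Consider the boxes with side lengths in $(2\epsilon,4\epsilon]$ and $(2\eta,4\eta]$. For each of them $\alpha\in V_u(I)$ for some $I=[i\epsilon,(i+1)\epsilon]$. The kernel of restriction to $\{v\ge t\}$ increases with $t$, so for fixed $I$ the left endpoint of $I_v(\alpha)$ takes at most $\dim V_u(I)$ values. Hence these boxes cover area at most $32\epsilon\eta N_u(\epsilon)$, and by symmetry at most $32\epsilon\eta N_v(\eta)$. The geometric mean of these bounds is at most $32M\sqrt L\,(\epsilon\eta)^{1-q/2}$. Summing over dyadic $\epsilon,\eta\le1$ gives $L\le C\sqrt L$.
\end{proof}

\section{Polygons and planes in the Davis--Moussong complex}
\label{sec:Coxeter}

Let $(W,S)$ have nerve $K_n$ with $n\ge5$. The vertices, edges, and polygons of $\Sigma$ correspond to the cosets $wW_T$ of rank $|T|=0,1,2$. A coset of rank three spans a convex \emph{plane}, whose limit set is a triangle circle; see \cite{Davis}. Since $\Sigma\cup\partial W$ is compact and contractible, we have $\check H^1(\partial W)\cong H^2_c(\Sigma)$, compatibly with restriction to planes. Each polygon $\sigma$ defines a class $[\sigma]\in H^2_c(\Sigma)$.

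\begin{rem}
\label{rem:Aut}
A cellular isomorphism $\Sigma'\to\Sigma$ induces at each vertex a bijection $S'\to S$ that preserves labels. Since two generators alternate around each polygon, adjacent vertices give the same bijection. Thus the isomorphism is an isomorphism of labeled nerves followed by an element of $W$. For $W=W_{n,m}$ we get $\Aut\Sigma=W\rtimes\Sym(n)$.
\end{rem}

\begin{prop}
\label{prop:Polygons}
Let $W$ and $W'$ be as in Theorem~\ref{thm:Main}.
\begin{enumerate}
\item\label{item:Min} Each nonzero class in $H^2_c(\Sigma)$ is nontrivial on at least $n-2$ planes. The map $\sigma\mapsto[\sigma]$ is a bijection onto the set of classes that are nontrivial on exactly $n-2$ planes.
\item\label{item:Rebuild} A linear isomorphism $H^2_c(\Sigma)\to H^2_c(\Sigma')$ that restricts to a bijection of polygon classes is induced by a unique cellular isomorphism.
\item\label{item:Rank} A subspace of dimension $d$ contains at most $\binom n2d$ polygon classes.
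\end{enumerate}
\end{prop}

\begin{proof}
Let $C^k$ be the vector space with basis the cosets of rank $k$, and let $d\colon C^k\to C^{k+1}$ send a coset to the sum of those containing it. This is the augmented chain complex of the Coxeter complex, in which a coset of rank $k$ is a simplex with $n-k$ vertices. The Coxeter complex is a flag complex, and it is contractible since $W$ is infinite \cite[Chapters~3 and~4]{AB}. So $C^*$ is exact.

A nonzero simplicial $p$--cycle with $p\ge1$ has at least $p+2$ simplices, because each of its simplices has a different neighbor across each facet. If equality holds, any two of the simplices share a facet. They then have $p+2$ vertices in all, and by the flag property they bound a simplex. Thus for $k=1,2,3$ the nonzero elements of $\ker d\subset C^k$ with smallest support have $n-k+1$ terms, and $d$ puts the cosets of rank $k-1$ in bijection with them.

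Now $d$ identifies $H^2_c(\Sigma)=C^2/dC^1$ with $\ker d\subset C^3$, and the coefficient of a plane in $d\alpha$ is the restriction of $\alpha$ to that plane. This proves (\ref{item:Min}). In (\ref{item:Rebuild}), the bijection of polygons preserves $\ker d\subset C^2$, so it induces a bijection of edges commuting with $d$. In the same way this induces a bijection of vertices. The result is an isomorphism of face posets.

For (\ref{item:Rank}), it suffices to show that polygons with distinct shortest vertices have independent classes. Among finitely many such polygons, choose one, $xW_{\{s,t\}}$, whose shortest vertex $x$ is as long as possible. At most two generators $r$ satisfy $|xr|<|x|$, since those generators span a finite group. So $x$ is the shortest vertex of some plane $xW_{\{r,s,t\}}$, and this plane contains none of the other polygons.
\end{proof}

\section{Graphs that approximate the boundary}
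\label{sec:Graphs}

In Sections~\ref{sec:Graphs}--\ref{sec:Pinching} we let $W=W_{n,m}$ with $n\ge5$ and $m\ge10$, and we set $b=n-2$ and $Z=\partial W$. Write $x\le w$ if some reduced word for $w$ begins with a reduced word for $x$. Recall that if $r,s\le w$, then the longest element of $\langle r,s\rangle$ is $\le w$. For distinct generators $r,s,t$,
\begin{equation}
\label{eq:Prefix}
\text{no element $w$ satisfies both $st\le w$ and $r\le w$.}
\end{equation}
Indeed a shortest counterexample would have $srs\le w$, and then $rs\le sw$ and $t\le sw$ would give a shorter one.

\begin{defn}[Cells]
The \emph{sector} of the polygon $x\langle s,t\rangle$ at its vertex $x$ is the set $\{xw\mid s\not\le w,\ t\not\le w\}$. The $2m$ sectors of a polygon partition $W$, and only consecutive ones are joined by edges. The edges joining two consecutive sectors form half of a wall, which we call an \emph{end} of these sectors. The reflection in that wall exchanges the two sectors. A \emph{chain} is a sequence of consecutive sectors.

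The \emph{hub} of a directed edge $(x,xg)$ is the set of $xw$ such that $g\le w$ and $ghg\not\le w$ for all generators $h\ne g$. It is the union of $\{xg\}$ and, for each $h\ne g$, the sector $X_h$ of $x\langle g,h\rangle$ at $xgh$. Its $n-1$ ends are those that contain the edges $(xgh,xghg)$. Sectors and hubs are called \emph{cells}.
\end{defn}

By \eqref{eq:Prefix}, applied to $w$ and to $gw$, we have $ghg\le w$ for at most one pair $\{g,h\}$, and then no third generator is $\le w$. Sorting elements by this pair splits each cell into disjoint \emph{children}, as follows.
\begin{itemize}
\item The sector of $x\langle s,t\rangle$ at $x$, with $x$ removed, consists of the $b$ hubs of the edges $(x,xg)$ with $g\ne s,t$, together with the following chains. Hubs $g$ and $h$ are joined by a chain of $2m-5$ sectors of $x\langle g,h\rangle$. Hub $g$ is joined to the two ends by \emph{half-chains} of $m-3$ sectors of $x\langle s,g\rangle$ and of $x\langle t,g\rangle$.
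\item The hub of $(x,xg)$, with $xg$ and the vertices $xgh$ removed, consists of the children of the sectors $X_h$. Write $(h,k)$ for the hub of $(xgh,xghk)$. The only overlap of $X_h$ and $X_k$ is the last sector of their half-chains in the polygon $xg\langle h,k\rangle$. These two half-chains form one chain of $2m-7$ sectors from $(h,k)$ to $(k,h)$.
\end{itemize}
Each end, with its first edge removed, splits into $b$ ends of half-chains, which we call its children.

Let $G_0$ be the cycle formed by the sectors of one polygon. Let $G_{k+1}$ be the graph whose vertices are the children of the cells of $G_k$ and whose edges are their common ends. We call $k$ the \emph{generation} of a cell of $G_k$. For $k\ge1$, the graph $G_k$ consists of hubs joined by chains of between $2m-7$ and $2m-5$ sectors, which we call \emph{legs}. Different legs lie on different polygons, since a leg uses more than half of the vertices of its polygon.

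Form a graph $\sG$ from $\bigsqcup G_k$ by joining each cell to its children. Send each $w\in W$ to the last cell that contains it. This map is onto and sends adjacent vertices to equal or adjacent vertices, and the preimages of edges are uniformly bounded. So it is a quasi-isometry, and $\partial\sG=Z$. Each point of $Z$ is the limit of a descending ray of cells. A path that crosses a cell from one end to another crosses at least two of its children. Hence two descending rays have the same limit if and only if they are equal or adjacent in every generation.

Thus the limit sets $\Lambda A$ of the cells of $G_k$ cover $Z$, and two of them meet only along the limit set of a common end. Their diameters tend to zero as $k\to\infty$. They are connected, being Hausdorff limits of connected graphs.

\begin{prop}
\label{prop:Cells}
There are constants $D$ and $j_0$, depending on $m$ and $n$, such that the following holds. For a cell $A$ of $G_k$ with $k\ge1$, let $A^*$ and $A^{**}$ be the balls about $A$ in $G_k$ of radius $1$ and $D$.
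\begin{enumerate}
\item\label{item:Routes} Given two ends of any cell, their children are matched by $b$ disjoint routes in that cell, each made of at most four hubs and five chains.
\item\label{item:Detour} Any two cells at distance $2$ or $3$ from $A$ are joined by a path in $A^{**}-A^*$. If $B$ descends from $A$ through at least $j_0$ generations, then $B^{**}$ and its neighbors lie in $A^*$.
\item\label{item:Support} If $H$ is an end between two sectors of $\sigma$, then $[\sigma]$ vanishes on each closed subset of $Z-\Lambda H$.
\end{enumerate}
\end{prop}

\begin{proof}
Claim (\ref{item:Routes}) is clear for a sector. For the ends $h,h'$ of a hub, take the route through $(h,h'),(h',h)$ and the routes through $(h,k),(k,h),(k,h'),(h',k)$.

The hubs of $G_k$ fall into groups of $b\ge3$ that are pairwise joined by legs. The $n-1$ groups inside a hub of $G_{k-1}$ are pairwise joined, and adjacent cells of $G_{k-1}$ are joined by $b$ disjoint legs. So any one hub or leg can be avoided by a bounded detour, which gives $D$. A path from $B$ that leaves $A^*$ crosses at least $2^{j_0}$ cells, which gives $j_0$.

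Finally, the $1$--cochain $H$ has coboundary $\sigma$, and its support accumulates only on $\Lambda H$.
\end{proof}

\section{Harmonic functions on the graphs}
\label{sec:Harmonic}

The goal of this section is Proposition~\ref{prop:Star}, which says that a harmonic function must take separated ranges of values on the ends of many legs. Here both $m$ and $n$ exceed a large absolute constant, and \emph{all constants $C$ are absolute}. For $q>1$ let $q'=q/(q-1)$, and set
\[
 \delta=b^{-1/q},\qquad \lambda=m^{1/q'}\delta.
\]
We restrict $q$ to the interval on which $\frac1{28}\le\lambda\le2$. One of $q,q'$ is at most $2$, so $\delta^{-1}\ge\min(\sqrt b,\sqrt m/2)$. Thus $\delta$ is as small as we wish.

Regard $G_N$ as a metric graph with unit edges. We identify a cell of generation $N-j$ with the subgraph formed by its descendants and their half-edges, and we say that it has \emph{height} $j$. Each of its ends $H$ becomes a set of $b^j$ midpoints, and $\bar u(H)$ denotes the mean of $u$ on this set. Put $\|u\|_A=(\int_A|u'|^q)^{1/q}$. All sectors of one height are isomorphic, as are all hubs.

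Let $c_j$ be the least norm of a function on a sector of height $j$ that equals $0$ on one end and $1$ on the other. A \emph{ramp} is an affine function of the minimizer, or a sequence of these along a chain with equal increments. A ramp with total increment $1$ over $l$ sectors has norm $c_jl^{-1/q'}$. Let $r_j$ be the least constant such that
\[
 |\bar u(H)-\bar u(H')|\le r_j\|u\|_A
\]
for any two ends of any cell $A$ of height $j$. Define $r_j^*$ in the same way for the outer ends of chains of at most $2m$ sectors. Then $c_0=r_0=1$ and $c_jr_j\ge1$, and $r_j^*\le(2m)^{1/q'}r_j$. We claim that
\begin{equation}
\label{eq:OneStep}
 c_{j+1}\le c_j/\lambda,\qquad r_{j+1}\le\delta(4r_j+5r_j^*)\le14\lambda r_j.
\end{equation}
For the first bound, use ramps on the $2b$ half-chains and the constant $1/2$ elsewhere. For the second, average over the routes of Proposition~\ref{prop:Cells}(\ref{item:Routes}) and apply H\"older's inequality.

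We also allow abstract chains of any length, built from a sector by repeated reflection. If $u$ takes constant values $a,a'$ on the outer ends of a chain of $l$ sectors, then
\begin{equation}
\label{eq:Fold}
 c_j|a-a'|\le l^{1/q'}\|u\|.
\end{equation}
Indeed, fold the restrictions $u_1,\dots,u_l$ onto one sector. Then $\sum(-1)^iu_i$ is constant on each end, and the two constants differ by $|a-a'|$.

\begin{prop}
\label{prop:Extend}
Suppose $c_ir_i\le K$ for $i\le j$. Let $u$ be a function on a sector $X$ of height $j$ with ends $H,H^+$, and let $t\in\mathbb{R}$. Then some function $\omega$ equals $u-t$ on $H$, vanishes on $H^+$, and satisfies $\|\omega\|_X\le CK\|u\|_X+c_j|\bar u(H)-t|$.
\end{prop}

\begin{proof}
Each descendant $E$ of $H$, including $H$, is an end of a sector $X(E)\subseteq X$. Let $a(E)$ be the mean of $u$ on the \emph{other} end of $X(E)$. Let $\Omega(E)$ be $X(E)$ with the sectors $X(E_g)$ removed, where $E_g$ runs over the children of $E$. The sets $\Omega(E)$ have disjoint interiors. If the $E_g$ have height $i$, then
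\begin{equation}
\label{eq:Tree}
 \Bigl(\sum_g|a(E_g)-a(E)|^q\Bigr)^{1/q}\le Cm^{1/q'}r_i\|u\|_{\Omega(E)}.
\end{equation}
To see this, travel from $X(E_g)$ to hub $g$, then to hub $h$, and then to the other end of $X(E)$. The change in the mean is at most $Cm^{1/q'}r_i(x_g+y_{gh}+z_h)$, where $x_g,y_{gh},z_h$ are the norms of $u$ on the three parts of this route. Average over $h$ and take the $\ell^q$ norm in $g$. Each of the three terms contributes at most $2\|u\|_{\Omega(E)}$, which proves \eqref{eq:Tree}.

Define $w$ on $\Omega(E)$ to be the ramp from $a(E)$ to $a(E_g)$ on the $m-4$ sectors between hub $g$ and $X(E_g)$, and to be $a(E)$ elsewhere. On the sectors $X(E)$ of height zero let $w=u$. Then $w=u$ on $H$ and $w=a(H)$ on $H^+$, and \eqref{eq:Tree} gives $\|w\|\le CK\|u\|$. To obtain $\omega$, add to $w-a(H)$ the ramp that equals $a(H)-t$ on $H$ and $0$ on $H^+$.
\end{proof}

\begin{prop}
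\label{prop:Duality}
We have $c_jr_j\le C$ and $C^{-1}\le c_{j+1}/c_j\le C$ for all $j$.
\end{prop}

\begin{proof}
Assume $c_ir_i\le K$ for $i\le j$, and fix an integer $k\le m$. Let $u$ have norm $1$ on a chain of at most $2m$ sectors of height $j$, and let $\Delta$ be the absolute difference of its means on the outer ends. If the chain has at most $2k$ sectors, then $\Delta\le2kr_j$. Otherwise, delete fewer than $k$ sectors from each side so that $u$ has norm at most $k^{-1/q}$ on each extreme sector. This changes $\Delta$ by at most $2kr_j$.

Let $X$ be an extreme sector, with outer end $H$, and put $t=\bar u(H)$. Attach at $H$ a chain of $k$ doubles of $X$ along $H^+$. Let $\varphi$ be the even extension of $u-t$ to the double. Let $\omega$ be given by Proposition~\ref{prop:Extend} on its first half and be zero on its second half. On the $i$th double use the function $t+(1-i/k)\varphi+\omega/k$. This extends $u$ continuously, finishes with the constant $t$, and adds norm at most $2+CK/k$. Do this on both sides and apply \eqref{eq:Fold} to the resulting chain of at most $6m$ sectors. We obtain
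\[
 c_jr_j^*\le2kK+Cm^{1/q'}(1+K/k).
\]
By \eqref{eq:OneStep}, $c_{j+1}r_{j+1}\le C_1(1+K/k+k\delta K)$ for an absolute $C_1\ge1$. If $K=2C_1$ and $k=\lceil4C_1\rceil$, this is at most $K$ once $\delta$ is small. The first claim follows by induction, and the second then follows from \eqref{eq:OneStep}.
\end{proof}

Average the increments $a(E_g)-a(E)$ over each generation below $H$. By \eqref{eq:Tree} and Proposition~\ref{prop:Duality}, the mean of $|u-a(H)|$ on $H$ is at most
\[
 \Bigl(\delta^j+C\sum_{i=1}^{j}\delta^im^{1/q'}r_{j-i}\Bigr)\|u\|_X\le C\|u\|_X/c_j.
\]
So every median of $u$ on $H$ lies within $C\|u\|_X/c_j$ of $\bar u(H)$. This has two consequences.
\begin{itemize}
\item[(M1)] Medians on any two ends of a chain of $l$ sectors of height $j$ differ by at most $Cl^{1/q'}\|u\|/c_j$.
\item[(M2)] Medians on $H$ and on a child of $H$ differ by at most $Cm\|u\|_X/c_j$.
\end{itemize}
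Below we use the lower median, which commutes with nondecreasing maps.

A function $h$ is \emph{harmonic} on a union of cells if it minimizes the norm among functions with the same values on the outer ends. It is then piecewise linear and obeys the maximum principle, and $\int|h'|^{q-2}h'\varphi'=0$ for each test function $\varphi$ that vanishes on the outer ends. If $\psi\ge0$ vanishes there, then
\begin{equation}
\label{eq:Cacc}
 \|\psi h'\|_{L^q}\le e\,\osc(h)\,\|\psi\|.
\end{equation}
This follows by normalizing so that $0\le h\le1$ and testing with $\psi^qe^{qh}$.

\begin{prop}
\label{prop:Decay}
Let $h$ be harmonic on a chain $R$, with median at most $t$ on each end in $R$. Let $R'$ be $R$ with $k$ sectors deleted from each side. Then $F=(h-t)_+^2$ satisfies $\|F\|_{R'}\le Ck^{-1}\|F\|_R$.
\end{prop}

\begin{proof}
Let $X$ be the $i$th deleted sector, counting outward. Since $F$ has median zero, Proposition~\ref{prop:Extend} gives a function $\omega$ that equals $F$ on the inner end of $X$, vanishes on the outer end, and has $\|\omega\|_X\le C\|F\|_X$. Replacing $\omega$ with $\min(\omega_+,F)$, we may assume $0\le\omega\le F$. Where $F>0$, define $\psi=1-i/k+\omega/(kF)$ on $X$ and $\psi=1$ on $R'$. This function is continuous on $\{F>0\}$ and vanishes on the outer ends of $R$. Furthermore $|F\psi'|\le(|\omega'|+|F'|)/k$. Testing with $\psi^q(h-t)_+^{q+1}$ and applying H\"older's inequality gives $\|\psi F'\|_{L^q}\le2\|F\psi'\|_{L^q}$.
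\end{proof}

\begin{prop}
\label{prop:Harnack}
Let $l=\lceil\sqrt m\,\rceil$. If $h$ is harmonic on a chain $R$ of $4l$ sectors with central end $H$, then $\osc(h,H)\le\frac14\osc(h,R)$.
\end{prop}

\begin{proof}
Assume $\osc(h,R)=1$. Let $j$ be the height, and let $k=\lceil m^{1/4}\rceil$. By \eqref{eq:Cacc}, the norm of $h$ on the central $2l$ sectors is at most $Cc_jl^{-1/q'}$. Let $\mu$ be the median of $h$ on $H$. By (M1), all medians within $8k+1$ sectors of $H$ are at most $t_0=\mu+C\delta^{1/4}$.

For a descendant $E$ of $H$, let $U(E)$ be the union of the two sectors with end $E$. Write $F_i=(h-t_i)_+^2$. Eight applications of Proposition~\ref{prop:Decay} give $\|F_0\|_{U(H)}\le\epsilon c_j$ with $\epsilon=Cm^{-2}$. Set $t_{i+1}=t_i+(Cm4^{-i}\epsilon)^{1/2}$. We claim that for each $E$ that is $i$ generations below $H$, the median of $h$ on $E$ is at most $t_i$ and
\[
 \|F_i\|_{U(E)}\le4^{-i}\epsilon c_{j-i}.
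\]
Assume this for $E$. A child $E'$ of $E$ is the central end of a leg of $2m-6$ sectors inside $U(E)$. By (M1) and (M2), the medians of $F_i$ along this leg are at most $Cm4^{-i}\epsilon$, so those of $h$ are at most $t_{i+1}$. Since $|F_{i+1}'|\le|F_i'|$, Propositions~\ref{prop:Decay} and~\ref{prop:Duality} give the claim for $E'$.

When $i=j$, the end $E$ is a single point. Therefore $h\le\mu+C\delta^{1/4}+Cm^{-1/2}$ on $H$. Apply the same argument to $-h$.
\end{proof}

Call an end in a leg $\tau$ \emph{inner} if at least $2l$ sectors separate it from each hub. Let $\gap(u,\tau)$ be the largest value of $(\min_Hu-\max_{H'}u)_+$ over inner ends $H,H'$ of $\tau$. Choose in each leg a \emph{middle end} as close as possible to its center. For a hub $Y$, let $T(Y)$ be the union of $Y$ and its legs up to their middle ends, and let $T^+(Y)$ be the union of $Y$ and its entire legs.

\begin{prop}
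\label{prop:Star}
If $h$ is harmonic on $T^+(Y)$, then
\[
 \osc\bigl(h,T(Y)\bigr)\le\frac{\delta}{10}\osc\bigl(h,T^+(Y)\bigr)+4m^4\max_{\tau\subset T^+(Y)}\gap(h,\tau).
\]
\end{prop}

\begin{proof}
We may assume that $h$ has range $[0,1]$ and that all gaps are less than $m^{-4}/4$. Let $o_i$ be the oscillation of $h$ on a leg with $2li$ sectors deleted from each side. The maximum principle and Proposition~\ref{prop:Harnack} give $o_i\le o_{i-1}/2+m^{-4}/4$. After $\lfloor\sqrt m/3\rfloor$ steps, more than $m/2$ central sectors remain, and the oscillation on them is at most $m^{-4}$.

By \eqref{eq:Cacc}, $h$ has norm at most $Cm^{-4}c_j$ on each of the $b+1$ sectors that adjoin $T(Y)$. Let $\psi$ equal $1$ on $T(Y)$ and ramp down to $0$ across these sectors. Testing with $\psi h$ gives
\[
 \|h\|_{T(Y)}^q\le(b+1)(Cm^{-4}c_j)^{q-1}c_j,
\]
so $\|h\|_{T(Y)}\le C\delta^3c_j$. Hence the means on the middle ends differ by at most $Cm^{1/q'}\delta^3\le C\delta^2$. By the maximum principle, $\osc(h,T(Y))\le C\delta^2+2m^{-4}$. This is at most $\delta/10$, since $\delta$ is small and $m^{-1}\le28\delta$.
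\end{proof}

\section{Quasi-isometries do not pinch the boundary}
\label{sec:Pinching}

Fix $m_0\ge10$ such that Section~\ref{sec:Harmonic} applies whenever $m,n\ge m_0$, and fix a metric on $Z$. A \emph{plate} is a connected union of cells of one generation. The point of the next result is that $\eta$ does not depend on the quasi-isometry constants.

\begin{prop}
\label{prop:Pinch}
Let $m\ge m_0$ and $n\ge5$. Let $E_0,E_1$ be plates of the same generation with disjoint limit sets, and let $\rho>0$. There is $\eta>0$ such that the following holds for each homeomorphism $f$ of $Z$ induced by a quasi-isometry. If both sets $F_i=f^{-1}(\Lambda E_i)$ have diameter at least $\rho$, then the distance between them is at least $\eta$.
\end{prop}

From now on, constants may depend on $m,n,E_0,E_1,\rho$, but they depend on $f$ only when written $C_f$. Choose $k_0\ge1$ so that each $\Lambda A^{**}$ of generation $k_0$ has diameter less than $\rho$. The interiors of the sets $\Lambda A^*$ of any one generation cover $Z$. So it suffices to prove the following statement.
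\begin{itemize}
\item[$(*)$] If $A$ has generation $k_0+J$ and $\Lambda A^*$ meets both $F_0$ and $F_1$, then $J\le C$.
\end{itemize}

The \emph{cutoff} of a union $B$ of cells of generation $k$ equals $1$ on $B$, ramps down across the adjoining sectors of generation $k+1$, and vanishes elsewhere. For continuous $v$, let $M_v(\epsilon)$ be the number of cells $A$ with $\osc(v,\Lambda A)\ge\epsilon$. The maximal cells of smaller oscillation cover $Z$, and there are at most $C(1+M_v(\epsilon))$ of them. By Proposition~\ref{prop:Count},
\begin{equation}
\label{eq:NM}
 N_{v\circ f}(2\epsilon)=N_v(2\epsilon)\le C\bigl(1+M_v(\epsilon)\bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:Pinch} when $n<m_0$]
Here $q=1+\log b/\log(2m-6)$ is less than $2$. As the ramp on the limit set of a sector, use the function obtained by iterating indefinitely the construction for the first bound in \eqref{eq:OneStep}. Among the descendants $j$ generations down, it has oscillation $(2m-6)^{-j}$ on $(2m-6)^{qj}$ cells and is constant on the others. So the cutoff $v$ of $E_1$ has $M_v(\epsilon)\le C\epsilon^{-q}$. By stability of quasigeodesics, for each cell $B$ the connected set $f(\Lambda B)$ is covered by the limit sets of cells within distance $C_f$ of $f(B)$ in $\sG$. Hence $M_{v\circ f}(\epsilon)\le C_f\epsilon^{-q}$.

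Let $L=\lfloor J/j_0\rfloor$, which we may assume positive, and let $A_i$ be the ancestor of $A$ in generation $k_0+ij_0$. Let $u$ be the sum of the cutoffs of $A_1^*,\dots,A_L^*$. Then $M_u(\epsilon)\le CL\epsilon^{-q}$ for $\epsilon\le1$. By Proposition~\ref{prop:Cells}(\ref{item:Detour}), the complement of $A_0^*$ is connected, and so is each $A_{i-1}^*-A_i^*$. By Proposition~\ref{prop:Count} we have $V_u([i-1,i])=0$ for all integers $i$, so $V_u(I)=0$ when $|I|\ge2$.

Some $C_fL\epsilon^{-q}$ cells cover $Z$ and have oscillation less than $\epsilon$ for both $u$ and $v\circ f$. Since $q<2$, the image of $(u,v\circ f)$ has area zero. Apply Proposition~\ref{prop:Rectangle} and \eqref{eq:NM}, using $F_0$, $F_1$, and the limit sets of $A_L^*$ and of the complement of $A_0^*$. We get $L\le C$.
\end{proof}

For the rest of this section let $n\ge m_0$. We first choose $q$. We have $c_{i+j}\le Cc_ic_j$: given a function on a sector of height $i$, make it constant on each hub of height zero and its ends, and insert a ramp of height $j$ in each sector. We also have $r_{i+j}\le Cr_ir_j$: given a function at height $i+j$, its means on the ends of height $j$ interpolate to a function at height $i$ whose norm is at most $Cr_j$ times as large.

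So $\gamma(q)=\lim c_j^{1/j}$ exists, and it equals $\lim r_j^{-1/j}$ by Proposition~\ref{prop:Duality}. It is continuous in $q$ by H\"older's inequality, since a cell of height $j$ has at most $C^j$ edges. By \eqref{eq:OneStep}, $\gamma\ge2$ when $\lambda=\frac1{28}$ and $\gamma\le\frac12$ when $\lambda=2$. Fix $q$ with $\gamma(q)=1$. Submultiplicativity bounds $c_j$ and $r_j$ from below, and then Proposition~\ref{prop:Duality} bounds both from above.

Write $\bar u(A)$ for the mean of $u$ on a chosen end of $A$. If $B$ is a neighbor or child of $A$, we now have
\begin{equation}
\label{eq:Means}
 |\bar u(A)-\bar u(B)|\le C\|u\|_{A\cup B}.
\end{equation}

\begin{prop}
\label{prop:Oscillation}
Work in $G_N$, and let $B$ be a descendant $J$ generations below a cell $A$ of positive generation.
\begin{enumerate}
\item\label{item:Paths} If $u\le a$ on one path from $B^*$ to the complement of $A^{**}$, and $u\ge a'$ on another, then $a'-a\le C(J+1)^{-1/q}\|u\|_{A^{**}}$.
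\item\label{item:Holder} If $h$ is harmonic on $A^*$ and $J\ge3j_0$, then $\osc(h,B^*)$ and $\|h\|_{B^{**}}$ are at most $CJ^{-1/q}\osc(h,A^*)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose the first path crosses a sector $X$. It crosses two sectors among the children of $X$, and so on, giving $2^i$ disjoint crossed sectors after $i$ generations. At height zero their ends lie on the path. Averaging \eqref{eq:Means} over this binary tree gives $\bar u(X)\le a+C\sum_i2^{-i/q}\|u\|_X$. A similar bound holds for the second path. After leaving $A^*$ for the last time, each path crosses a sector at distance $2$ or $3$ from $A$. So Proposition~\ref{prop:Cells}(\ref{item:Detour}) and \eqref{eq:Means} give $a'-a\le C\|u\|_{A^{**}-A^*}$. The same holds for every $j_0$th cell between $A$ and $B$. These annuli have disjoint interiors, which proves (\ref{item:Paths}).

For (\ref{item:Holder}), let $A'$ be the ancestor of $B$ that is $j_0$ generations below $A$. Applying \eqref{eq:Cacc} to the cutoff of $(A')^{**}$ bounds the norm of $h$ there by $C\osc(h,A^*)$. The maximum principle provides the paths needed in (\ref{item:Paths}), and the bound on the oscillation follows. Apply that bound to the ancestor $j_0$ generations above $B$, and use \eqref{eq:Cacc} again to bound the norm.
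\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Pinch} when $n\ge m_0$]
Our strategy is to construct a function $v$ that separates the plates, and to bound the energy of $u=v\circ f$ independently of $f$.

\emph{Step 1: The function $v$.}
Let $v_N$ minimize the norm on $G_N$ subject to $v_N=i$ on $E_i$. Comparison with the cutoff of $E_1$ shows $\|v_N\|\le C$. By the maximum principle, each point $x$ is joined to $E_1$ by a path on which $v_N\ge v_N(x)$, and to $E_0$ by a path on which $v_N\le v_N(x)$. The proof of Proposition~\ref{prop:Oscillation}(\ref{item:Holder}) applies to $v_N$ on all sufficiently small cells; near $E_i$ one tests with $\psi^q(v_N-i)$ in place of \eqref{eq:Cacc}. Iterating that bound, and using part~(\ref{item:Paths}) with $J=0$, we find $\kappa<1$ such that for all $k\le N$,
\begin{equation}
\label{eq:v}
 \max_{A\in G_k}\osc(v_N,A^*)\le C\kappa^k,\qquad\sum_{A\in G_k}\osc(v_N,A^*)^q\le C.
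\end{equation}
Along a subsequence the numbers $\bar v_N(A)$ converge to a continuous function $v$ on $\sG\cup Z$, whose oscillations obey the same bounds. Taking Hausdorff limits of paths shows that the superlevel and sublevel sets of $v$ in $Z$ are connected. So the nonempty superlevel sets of $u$ are continua containing $F_1$, and its nonempty sublevel sets are continua containing $F_0$. The cells of $G_N$ that meet a continuum form a connected subgraph. This gives the paths required by Proposition~\ref{prop:Oscillation}(\ref{item:Paths}) for any function close to $u$.

Let $\sE$ be the infimum of $\liminf\|u_i\|$ over all sequences of functions $u_i$ on graphs $G_{N_i}$ with $N_i\to\infty$ and $\sup|u_i-u|\to0$. Here $u$ is extended to $\sG$ by viewing $f$ as a quasi-isometry of $\sG$. By \eqref{eq:v} we have $\sum_{k\le N}\|u\|_{G_k}^q\le C_fN$, so $\sE$ is finite. By a diagonal argument, fix a sequence with $\|u_i\|\to\sE$.

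\emph{Step 2: The gaps of $u$ are uniformly small.}
Define $\gap(u,\tau)$ using the limit sets of the inner ends, and let $g_k$ be the $\ell^q$ norm of the gaps of the legs of $G_k$. Suppose $\gap(u,\tau)>3\epsilon$. By Proposition~\ref{prop:Cells}(\ref{item:Support}), the class of the polygon of $\tau$ lies in $V_u([i\epsilon,(i+1)\epsilon])$ for some $i$. By Proposition~\ref{prop:Polygons}(\ref{item:Rank}) and \eqref{eq:NM}, there are at most $C(1+M_v(\epsilon/2))$ such legs in all generations. Integrating against $p\epsilon^{p-1}\,d\epsilon$ over $(0,1)$ and using \eqref{eq:v} gives, for $q<p<q+1$,
\[
 \sum_\tau\gap(u,\tau)^p\le C+C\sum_A\osc(v,\Lambda A)^p\le\frac C{p-q}.
\]
Since $G_k$ has at most $C^k$ legs, the left side is at least $\sum_kg_k^pC^{-k(p-q)}$. Letting $p\to q$, we conclude that
\begin{equation}
\label{eq:Gaps}
 \liminf_{k\to\infty}g_k\le C.
\end{equation}

\emph{Step 3: The function $u$ is almost harmonic.}
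For a hub $Y$ of $G_k$, let $h_i$ be the harmonic function on $T^+(Y)$ that agrees with $u_i$ on the outer ends. Put $d_i(Y)=\|u_i-h_i\|_{T^+(Y)}$. We claim that
\begin{equation}
\label{eq:Defect}
 \lim_{k\to\infty}\limsup_{i\to\infty}\sum_{Y\in G_k}d_i(Y)^q=0.
\end{equation}
Color the hubs with $n$ colors so that each leg joins hubs of different colors. Let $\tilde u_i$ result from replacing $u_i$ with $h_i$ at all hubs of one color. Then $\|\tilde u_i\|\le\|u_i\|$. If $k$ and then $i$ are large, the maximum principle shows that $(u_i+\tilde u_i)/2$ is uniformly close to $u$. By the definition of $\sE$, its norm is at least $\sE-o(1)$. The claim follows from the uniform convexity of $L^q$.

\emph{Step 4: The gaps control the energy.}
Let $o(Y)$ and $O(Y)$ be the oscillations of $u$ on the limit sets of $T(Y)$ and $T^+(Y)$. Take $k$ so large that these sets are smaller than $\rho$. Let $B$ be a descendant, $j\ge3j_0$ generations down, of a sector that adjoins an inner end in $T^+(Y)$. Up to errors that vanish as $i\to\infty$, Proposition~\ref{prop:Oscillation} gives
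\begin{align*}
 \osc(h_i,B)&\le Cj^{-1/q}O(Y),\\
 \osc(u_i,B)&\le C\|u_i\|_{B^{**}}\le Cd_i(Y)+Cj^{-1/q}O(Y).
\end{align*}
Since $u_i-h_i$ vanishes on the outer ends, \eqref{eq:Means} gives $|\bar u_i(B)-\bar h_i(B)|\le C_jd_i(Y)$. Hence $|u_i-h_i|\le Cj^{-1/q}O(Y)+C_jd_i(Y)$ on all inner ends, up to the same errors.

By Step~1, the extreme values of $u$ on $\Lambda T(Y)$ are attained on the middle ends. So Proposition~\ref{prop:Star} gives
\[
 o(Y)\le\Bigl(\frac\delta{10}+Cj^{-1/q}\Bigr)O(Y)+4m^4\max_{\tau\subset T^+(Y)}\gap(u,\tau)+C_j\liminf_{i\to\infty}d_i(Y).
\]
Fix $j$ so that $Cj^{-1/q}\le\delta/20$. Let $o_k$ be the $\ell^q$ norm of $o$ over the hubs of $G_k$. We have $O(Y)\le o(Y)+2\max o(Y')$, where $Y'$ runs over the $b+1$ hubs joined to $Y$. So the $\ell^q$ norm of $O$ is at most $5o_k/\delta$. By \eqref{eq:Defect},
\[
 o_k\le\tfrac34o_k+Cg_k+\epsilon_k\qquad\text{with }\epsilon_k\to0.
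\]
Choosing a value of $u$ on each $\Lambda A$ gives a function on $G_k$ of norm at most $Co_k$. Thus \eqref{eq:Gaps} implies $\sE\le C$.

In the situation of $(*)$, apply Proposition~\ref{prop:Oscillation}(\ref{item:Paths}) to $u_i$ and to paths that follow $F_0$ and $F_1$. In the limit we get $1\le C(J+1)^{-1/q}\sE$, so $J\le C$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:Proof}

We first convert Proposition~\ref{prop:Pinch} into a statement about lattices. Recall that a hyperbolic group acts properly and cocompactly on the space of distinct triples in its boundary \cite{Bowditch}.

\begin{prop}
\label{prop:Proper}
Let $W=W_{n,m}$ with $m\ge m_0$ and $n\ge5$. Let $G$ be the closure, in the homeomorphism group of $Z$, of the group induced by quasi-isometries. Then $G$ is locally compact and acts properly on distinct triples.
\end{prop}

\begin{proof}
Let $g_i$ be induced by quasi-isometries, and suppose they carry a convergent sequence of distinct triples to another such sequence. By symmetry and the Arzel\`a--Ascoli theorem, it suffices to show that the $g_i^{-1}$ are equicontinuous. Otherwise, along a subsequence, $x_i\to x$ and $y_i\to y\ne x$ while $g_ix_i$ and $g_iy_i$ converge to one point. The images of two entries of the triples stay away from that point. Let $z,z'$ be the limits of these entries.

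The Menger curve contains two disjoint continua joining $\{x,y\}$ to $\{z,z'\}$. Enlarge them to plates whose limit sets are disjoint neighborhoods of them. The images of these limit sets under $g_i$ have diameters bounded below, while their distance tends to zero. This contradicts Proposition~\ref{prop:Pinch}.
\end{proof}

Suppose $W'=W_{n',m'}$ is quasi-isometric to $W$, and use a quasi-isometry to identify $\partial W'$ with $Z$. Both groups act faithfully by Proposition~\ref{prop:Polygons}, so both are cocompact lattices in $G$. In particular, $G$ has a bi-invariant Haar measure $\nu$.

\begin{prop}
\label{prop:Area}
Almost every $g\in G$, viewed as a map $\partial W'\to\partial W$, is induced by a cellular isomorphism $\Sigma'\to\Sigma$.
\end{prop}

\begin{proof}
Make each polygon a regular hyperbolic polygon with angles $2\pi/3$. Then $\Sigma$ and $\Sigma'$ are $\CAT(-1)$, and each plane is isometric to $\Hyp^2$. Let $K$ and $K'$ be the fundamental chambers, of areas $a$ and $a'$.

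Choose relatively compact Borel sets $D,D'$ with $G=\bigsqcup wD=\bigsqcup D'w'$. Define $f_g\colon W'\to W$ by $gx'\in f_g(x')D$. The maps $f_g$ are quasi-isometries with uniform constants, and $f_{wgw'}(x')=wf_g(w'x')$. The action on triples shows that $f_g$ has boundary map $g$. Extend $f_g$ to be constant on each open chamber of $\Sigma'$.

For $y$ in the interior of a polygon $\sigma$, let $P_g(y)$ be the number of planes of $\Sigma'$ on which $g^*[\sigma]$ is nontrivial. By Proposition~\ref{prop:Polygons}(\ref{item:Min}), $P_g(y)\ge n'-2$.

Fix $l\ge7$. In each plane of $\Sigma'$, place the tiling by equilateral triangles with angles $2\pi/l$ at random, according to its isometry-invariant probability measure. Each tile $\Delta$ has area $\pi(1-6/l)$. The images of its vertices under $f_g$ span a geodesic triangle in $\Sigma$. By Reshetnyak's theorem \cite{Reshetnyak}, that triangle bounds a $1$--Lipschitz image of its comparison triangle in $\Hyp^2$. Let $B_g(\Delta)$ be the set of points of open polygons at which this filling has odd degree. It has area at most $\pi$, and it does not depend on the filling since $H_2(\Sigma)=0$.

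On each plane the fillings form a map at bounded distance from $f_g$. Its degree at $y$ is odd exactly when $g^*[\sigma]$ is nontrivial on that plane. So almost every $y$ lies in at least $P_g(y)$ of the sets $B_g(\Delta)$.

Let $\Phi(g)$ be the expected value of $\sum\area(B_g(\Delta)\cap K)$, where the sum is over tiles centered in $K'$. Each polygon of $\Sigma'$ lies in $n'-2$ planes, so the expected number of such tiles is $(n'-2)a'/\bigl(\pi(1-6/l)\bigr)$. Computing $\int_G\Phi\,d\nu$ in two ways gives
\[
 \int_{D'}\int_KP_g(y)\,dy\,d\nu\le\int_{D'}\sum_{w'}\Phi(gw')\,d\nu=\int_D\sum_w\Phi(wg)\,d\nu\le\frac{(n'-2)a'\nu(D)}{1-6/l}.
\]
Letting $l\to\infty$, we get $a\nu(D')\le a'\nu(D)$. Exchanging the two groups and replacing $g$ with $g^{-1}$ gives the opposite inequality. Therefore $P_g(y)=n'-2$ almost everywhere on $D'\times K$, and by equivariance almost everywhere on $G\times\Sigma$.

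By Proposition~\ref{prop:Polygons}(\ref{item:Min}), for almost every $g$ the map $g^*$ sends polygon classes to polygon classes. By symmetry, so does its inverse. Propositions~\ref{prop:Polygons}(\ref{item:Rebuild}) and~\ref{prop:Faithful} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
A homeomorphism as in (\ref{item:Circles}) preserves the number of planes on which a class is nontrivial. By Proposition~\ref{prop:Polygons}, it acts on cohomology as a unique cellular isomorphism does. By Proposition~\ref{prop:Faithful}, it is induced by that isomorphism.

Next let $m\ge m_0$. If $W'$ is quasi-isometric to $W$, then $m'\ge4$, and Proposition~\ref{prop:Area} shows that $\Sigma'\cong\Sigma$. Applying that proposition with $W'=W$ shows that $\Aut\Sigma$ is a subgroup of full measure in $G$, so $G=\Aut\Sigma$. Quasisymmetric maps between boundaries of hyperbolic groups are induced by quasi-isometries \cite{Paulin}, and quasi-isometries with the same boundary map are at bounded distance. This proves (\ref{item:QS}), and it proves (\ref{item:QI}) for $m\ge m_0$.

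Finally let $m=3$, and let $f\colon\Sigma'\to\Sigma$ be a quasi-isometry. Then $W'$ is not hyperbolic, so $m'=3$. All planes are flats, and by Caprace \cite{Caprace} both groups are hyperbolic relative to their three-generator special subgroups. Thus neighborhoods of distinct planes have uniformly bounded intersection, and each quasi-isometrically embedded Euclidean plane lies within a uniformly bounded distance of a plane \cite[Theorem~1.7]{DS}. Applying this to $f$ and to a quasi-inverse, we see that $f$ induces a bijection of planes, up to uniformly bounded Hausdorff distance.

After a bounded perturbation, $f$ is a proper homotopy equivalence, and its restriction to each plane is properly homotopic to a proper homotopy equivalence onto the corresponding plane. So $f^*$ preserves the number of planes on which a class is nontrivial. By Proposition~\ref{prop:Polygons}, $f^*=F^*$ for a unique cellular isomorphism $F$. Distinct planes define distinct functionals on $H^2_c$, so $f$ and $F$ induce the same bijection of planes. Each vertex lies in two distinct planes. Hence $f$ is at bounded distance from $F$.
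\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main}]
The first two claims follow from Theorem~\ref{thm:Main}(\ref{item:QI}) and Remark~\ref{rem:Aut}. In both cases of the preceding proof, the distance from a quasi-isometry to its isomorphism is bounded in terms of the quasi-isometry constants. So the quasi-action on $\Sigma$ of a group quasi-isometric to $W_{n,m}$ is at bounded distance from a cellular action. That action is proper and cocompact, so its kernel is finite and its image has finite index in $\Aut\Sigma$.
\end{proof}

\end{document}
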